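\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb}

\def\Pic{{\rm Pic}}
\def\Aut{{\rm Aut}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\kk{\Bbbk}
\def\cO{{\mathcal O}}
\def\cY{{\mathcal Y}}
\def\simq{\sim_{\QQ}}
\def\dto{\dashrightarrow}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[Complete intersections in rationally connected varieties]{On complete intersections with trivial canonical class in rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that complete intersections with trivial canonical class and canonical singularities in rationally connected varieties are birationally bounded in each dimension, whatever the codimension. This removes both positivity assumptions from a theorem of Borisov and Li. More generally, we bound the non-uniruled strata of rationally connected dlt Calabi-Yau pairs with arbitrary rational coefficients. No smoothness, simple connectedness or vanishing of Hodge numbers is assumed.
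\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Most known Calabi-Yau varieties come from the adjunction formula: one writes the anticanonical class of an ambient variety $P$ as a sum of $k$ effective divisors and intersects them. It is natural to ask how much this construction can produce in a fixed dimension $n$ when $P$ and $k$ vary.

\medskip
Borisov and Li \cite{BL} proved that the outcome is birationally bounded under two positivity assumptions: the divisors are base point free, and $P$ has Gorenstein canonical singularities and big anticanonical class. Together with \cite[Corollary 10]{MST}, their argument even gives boundedness. Both assumptions are essential to the method, which polarizes the intersection by a sum of at most $n$ of the given divisors.

\medskip
Without positivity, Sano \cite{Sa} proved birational boundedness of anticanonical surfaces in threefolds and asked about Calabi-Yau hypersurfaces in rationally connected varieties of higher dimension. Birkar \cite[Theorem 1.6]{Bi5} bounded, up to isomorphism in codimension one, the rationally connected varieties underlying $\epsilon$-lc Calabi-Yau pairs. In both results the ambient dimension is fixed. Bounds for indices and complements in terms of the dimension of a minimal stratum are studied in \cite{FFMP}.

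\medskip
We show that rational connectedness of $P$ is all that is needed.

\smallskip
\noindent
{\bf Theorem \ref{main}.}
Fix $n$. Let $P$ be a normal Gorenstein rationally connected projective variety of dimension $n+k$, and let $F_1,\ldots,F_k$ be effective Cartier divisors with $\sum_i F_i\sim -K_P$. Let $X$ be an $n$-dimensional connected component of the scheme $\bigcap_i F_i$ which has canonical singularities. Then the set of all such $X$, for all $k$, is birationally bounded.

\medskip
Here the $F_i$ may be rigid or reducible, and $-K_P$ need not be nef or big. The variety $X$ may be singular, and its covers may have abelian or symplectic factors. The conclusion cannot be improved to boundedness, see Example \ref{unbounded}. We deduce the theorem from a statement about pairs, in which neither the dimension of $P$ nor the coefficients of $B$ are restricted.

\smallskip
\noindent
{\bf Theorem \ref{pairs}.}
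For every $n$ there is $v$ with the following property. Let $(P,B)$ be a dlt Calabi-Yau pair with $P$ rationally connected, and let $X$ be a non-uniruled stratum of dimension $n$. Then $X$ has a $v$-polarized model. In particular, the set of such $X$ is birationally bounded.

\medskip
As in \cite{BL}, the proof combines a bound in fixed ambient dimension with a reduction to ambient dimension at most $2n$. The first part rests on Birkar's theorems on Fano varieties and Fano fibrations. The reduction, Theorem \ref{red}, is the main new point. Instead of discarding some of the divisors through $X$, we move among all strata of the pair. To a stratum we attach the largest volume of a divisor on its rational quotient that fits into a fixed ample class. A stratum where this number is minimal turns out to be a divisor in a stratum with a smaller rational quotient. After at most $n$ steps we reach a rationally connected stratum. This argument needs a positive boundary, which a theorem of Koll\'ar and Xu provides at the price of a finite monodromy group. That group is treated separately.

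\smallskip
\noindent
{\bf Corollary \ref{hodge}.}
In each dimension, the varieties of Theorem \ref{main} have only finitely many stringy $E$-functions. In particular, the smooth ones have bounded Hodge numbers.

\medskip
Section \ref{sec.term} fixes the terminology and recalls the results that we use. Section \ref{boundsec} bounds polarizations in fixed dimension. Section \ref{secci} passes from complete intersections to Calabi-Yau pairs and studies their rational quotients. Section \ref{secred} reduces the codimension, and Section \ref{secmain} proves the main results. Examples and open questions are in Section \ref{seccomm}.

\section{Terminology}\label{sec.term}
Varieties are projective over $\CC$, except when we shrink the base of a morphism. We also consider generic fibers, that is, varieties over finitely generated extensions $\kk$ of $\CC$; for these we use the relative minimal model program (MMP). A variety is rationally connected if it is geometrically integral and its resolutions are geometrically rationally connected. A contraction is a surjective morphism of normal varieties with connected fibers. Boundaries have rational coefficients and Weil divisors have integer coefficients. We follow \cite{Ko1} for singularities of pairs, and use \cite{BCHM}, \cite{BDPP} and \cite{GHS} freely.

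\begin{definition}
A set of varieties is bounded (resp. birationally bounded) if its members are isomorphic (resp. birational) to fibers of one projective morphism of schemes of finite type.
\end{definition}

\begin{definition}
A Calabi-Yau pair is a log canonical (lc) pair $(P,B)$ with $K_P+B\simq 0$. An lc place is a prime divisor over $P$ of log discrepancy zero. If the pair is dlt, its strata are $P$ and the centers of the lc places. By adjunction, each stratum $S$ carries a dlt Calabi-Yau pair $(S,B_S)$.
\end{definition}

\begin{definition}
A geometrically integral variety $X$ is weak Calabi-Yau if it has canonical singularities and $K_X\simq 0$. It is $v$-polarized if it carries a big Weil divisor of volume at most $v$. A $v$-polarized model is a birational model which is a $v$-polarized weak Calabi-Yau variety. Over $\kk$, the model, the birational map and the divisor must be defined over $\kk$.
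\end{definition}

\begin{remark}\label{nonuni}
If $(X,\Delta)$ is a klt Calabi-Yau pair, then $X$ is non-uniruled if and only if $\Delta=0$ and $X$ is canonical, compare \cite{KL}. Likewise, a non-uniruled stratum of a dlt Calabi-Yau pair has zero boundary. So it is minimal and weak Calabi-Yau.
\end{remark}

\smallskip
We will use four known results repeatedly.

\smallskip
\noindent
{\bf (A)} \cite[Corollaries 1.4 and 1.6]{Bi4}. If $L$ is a big Weil divisor on a weak Calabi-Yau variety $X$ of dimension $n$, then $|mL|$ is birational for some $m=m(n)$. If $L$ is also nef and of bounded volume, then $X$ is bounded, and so is $(X,{\rm Supp}\,L)$ when $L\geq 0$. In particular, the ample model of a big Weil divisor of bounded volume is bounded.

\smallskip
\noindent
{\bf (B)} \cite[Theorems 4.40 and 4.45]{Ko1}. Let $h:P\to Z$ be a contraction from a dlt Calabi-Yau pair, and let $z\in Z$. The strata that are minimal among those whose image contains $z$ are $\PP^1$-linked over $Z$. Thus they have the same image, and they are birational through covering families of $h$-contracted rational curves in other strata. Minimal strata of crepant birational dlt Calabi-Yau pairs are birational. If a minimal stratum $X$ dominates $Z$, with Stein factorization $X\to Z'\to Z$, then $Z'\to Z$ is Galois and every element of its group lifts to a birational automorphism of $X$.

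\smallskip
\noindent
{\bf (C)} Let $f:V\to W$ be a contraction from a log smooth lc pair $(V,B)$ with $K_V+B\sim_{\QQ,f}E\geq 0$. Suppose that the horizontal part of $E$ is exceptional for a birational morphism of the generic fiber, and that each prime divisor of $W$ is dominated by a prime divisor not in $E$. Then the MMP over $W$ with scaling contracts $E$, is an isomorphism outside $E$, and ends with a $\QQ$-factorial dlt pair. Indeed, the horizontal part disappears after finitely many steps, and then \cite[Theorem 1.8]{Bi1} applies.

This produces dlt modifications. It also gives the following lifting property. Let $P\dto W$ be an almost holomorphic map with connected fibers from a Calabi-Yau pair, and suppose that each prime divisor of $W$ is dominated by a divisor of $P$. Then the map is a morphism on some crepant dlt model of the pair.

\smallskip
\noindent
{\bf (D)} For an almost holomorphic map with connected fibers from a Calabi-Yau pair to $W$, the canonical bundle formula reads $K_W+\Delta_W+M_W\simq 0$. The coefficient of $w$ in the discriminant $\Delta_W$ is one minus the lc threshold of the pullback of $w$ over its generic point. On a high enough model of $W$ the moduli part $M_W$ is nef and commutes with generically finite base change \cite{Am,FG}, and it is semiample by \cite{BFMT}. Hence, if the map is a morphism, $W$ carries a Calabi-Yau pair whose lc places are exactly the nontrivial restrictions of the lc places above.

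\medskip
We say that an lc place is rationally connected over $Z$ if it dominates $Z$ with rationally connected generic fiber. The following construction is standard, compare \cite{HX}.

\begin{lemma}\label{place}
Let $f:V\to W$ be a contraction.
\begin{itemize}
\item[(a)] Let $(V,\Delta)$ be klt and let $D\geq 0$. If $(V,\Delta+D)$ is lc but not klt and $-(K_V+\Delta+D)$ is $f$-ample, then one of its lc places is rationally connected over its image in $W$.
\item[(b)] Let $V$ be of Fano type over $W$ and let $(V,B)$ be lc with $K_V+B\sim_{\QQ,f}0$. If $Z\neq W$ is the image of an lc place, then some lc place is rationally connected over $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Take a log resolution with an effective exceptional divisor that is anti-ample over $V$. Add a small generic perturbation of a small multiple of it to the crepant pullback of $\Delta+cD$, with $c$ close to $1$. We obtain a divisor $\Theta$ with exceptional negative part such that $-(K+\Theta)$ is ample over $W$, one lc place $S$ has coefficient $1$, and the other coefficients are smaller. By the Koll\'ar-Shokurov connectedness theorem, $S\to W$ has connected fibers. Add a general relatively ample divisor equivalent to $-(K+\Theta)$ and contract the negative part of $\Theta$ by (C). By adjunction, the generic fiber of the transform of $S$ is of Fano type. So it is rationally connected \cite{HM,Zh}.

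\smallskip
(b) Work near the generic point of $Z$. Choose a klt pair $(V,\Delta_1)$ with $-(K_V+\Delta_1)$ ample over $W$, and a Cartier divisor $\Gamma$ which contains $Z$ and no other image of an lc place. Put $\Delta=(1-t)B+t\Delta_1$ and $D=c_tf^*\Gamma$, where $c_t$ is the lc threshold. Then $c_t\to 0$ as $t\to 0$. For small $t$, the lc places of $(V,\Delta+D)$ are lc places of $(V,B)$ with image $Z$, and (a) applies.
\end{proof}

\section{Bounds on polarizations in fixed dimension}\label{boundsec}
In this section we show that bounds for the base and the fiber of a fibration give a bound for the total space. We then treat strata of rationally connected pairs of bounded dimension, and varieties with a rationally connected finite quotient.

\begin{lemma}\label{gen}
Let $g:V\to Z$ be a contraction, $z=\dim Z$, and let $H$ be an ample base point free Cartier divisor on $Z$. Let $\Delta\geq 0$ be such that $(V,\Delta)$ is lc over the generic point of $Z$. If $M$ is a Weil divisor with $M\simq e(K_V+\Delta)$ for an integer $e\geq 1$, then $g_*\cO(M)\otimes\cO(e(z+1)H)$ is generically generated by global sections.
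\end{lemma}

\begin{proof}
Write $M=e(K_V+\Delta)+\frac 1m{\rm div}\,\varphi$. On a log resolution, start with the strict transform of $\Delta$ plus the reduced exceptional divisor. Lower the exceptional coefficients by less than $\frac 1e$, and the vertical coefficients that exceed $1$ by multiples of $\frac 1e$. We can thus obtain a boundary $\Delta'$ for which $M'=e(K+\Delta')+\frac 1m{\rm div}\,\varphi$ is integral. The direct image of $\cO(M')$ is a subsheaf of full rank in $g_*\cO(M)$. Its twist by $e(z+1)H$ is $0$-regular, hence globally generated, by \cite[Theorem 1.7]{PS}.
\end{proof}

\smallskip
Over $\CC$, statements close to the next one are proved in \cite{Ji,JJZ}. We need the polarization to be defined over $\kk$, so we give a proof. It uses Viehweg's determinant trick \cite{Vi}.

\begin{proposition}\label{glue}
For all $n$ and $v$ there is $v'$ with the following property. Let $g:X\to Z$ be a contraction over $\kk$, with $X$ weak Calabi-Yau of dimension at most $n$. Suppose that $Z$ has an ample base point free Cartier divisor $H$ with $H^{\dim Z}\leq v$, and that the generic fiber $F$ has a $v$-polarized model over $\kk(Z)$. Then $X$ has a $v'$-polarized model over $\kk$.
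\end{proposition}

\begin{proof}
We may assume that $0<z=\dim Z<\dim X$ and that $X$ is $\QQ$-factorial and terminal. Every weak Calabi-Yau model of $F$ is then a birational contraction of $F$, so $F$ itself is $v$-polarized. By (A), a general member $L$ of the moving part of a bounded multiple of the polarization is reduced and defines a birational map. Extend $L$ to $X$ and run the $L$-MMP over $Z$. Now $L|_F$ is nef, and its volume and $r=h^0(F,L)$ are bounded.

By (A), the pairs $(F,L)$ and $(F^r,\sum_i p_i^*L)$ are geometrically bounded, where $p_i$ are the projections. Thresholds of divisors of bounded degree on bounded canonical varieties are bounded below \cite[Theorem 1.8]{Bi3}. So there is a bounded integer $e$ such that $(F,\frac 1eD)$ and $(F^r,\frac 1e\Gamma)$ are lc for all effective $D\simq L$ and $\Gamma\simq\sum_ip_i^*L$, over any extension of $\kk(Z)$.

\smallskip
We first construct a big divisor. Put $V=g_*\cO(L)$ and let $\delta$ be a Weil divisor representing $\det V$. Let $Z^\circ\subseteq Z$ be a smooth open set with complement of codimension at least two, over which $g$ is flat and $V$ is locally free. Let $g':X'\to Z$ be the normalized main component of the $r$-fold fiber product of $X$ over $Z$. Over $Z^\circ$, the inclusion $\det V\subset V^{\otimes r}$ gives an effective divisor $\Gamma\sim\sum_ip_i^*L-g'^*\delta$. Extend it to an effective $\QQ$-divisor on $X'$ so that
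$$M=\Gamma+eK_{X'}-e\sum_ip_i^*K_X$$
is integral. Then $M\simq e(K_{X'}+\frac 1e\Gamma)$.

Let $X_0$ be the smooth locus of $g^{-1}(Z^\circ)$. Its $r$-fold fiber product is integral and Gorenstein, with dualizing divisor $\sum_ip_i^*K_X-(r-1)g'^*K_Z$. Pluricanonical forms on the normalization descend to it, because they vanish along the conductor. Flat base change therefore gives an inclusion of full rank
$$g'_*\cO(M)\subseteq V^{\otimes r}(-\delta-e(r-1)K_Z)$$
over $Z^\circ$. The class $K_Z+(z+1)H$ is effective, as one sees from a finite map to $\PP^z$. Put $c=er(z+1)$. By Lemma \ref{gen}, the sheaf $V^{\otimes r}(-\delta+cH)$ is generically generated by its sections over $Z^\circ$. Multiplying sections, we see that
$$N=rL-g^*\delta+(c+1)g^*H$$
is big, provided that we extend it from $g^{-1}(Z^\circ)$ with large coefficients along the remaining divisors.

\smallskip
To bound the volume of $N$ we may pass to the algebraic closure of $\kk$. Let $C\subset Z^\circ$ be the intersection of $z-1$ very general members of $|H|$, and let $X_C$ be its preimage. Then $K_{X_C}\simq(z-1)g^*H$, and the direct image of $\cO_{X_C}(L)$ is $V|_C$. Suppose that $N-bg^*H$ is $\QQ$-effective on $X_C$, and put $t=\frac 1r(\delta+(b-c-1)H)\cdot C$. Choose a divisor $G$ on $C$ with $t-1\leq\deg G<t$. Then $L-g^*G\simq D\geq 0$ on $X_C$. Lemma \ref{gen}, applied to $(X_C,\frac 1eD)$, shows that $V|_C(-G+e(z+1)H)$ is generically generated. So it has nonnegative degree, which gives
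$$b\leq a:=2c+r+1.$$
Now restrict sections of $jN$ successively to the preimages of $z$ very general members of $|H|$. Each of the $z$ varieties from which we restrict is covered by varieties $X_C$, so at each step at most $aj+1$ twists contribute. For divisible $j$ we get
$$h^0(X,jN)\leq(aj+1)^z\,H^z\,h^0(F,jrL),$$
and the volume of $N$ is bounded.
\end{proof}

\smallskip
The next proof uses a tower of Mori fiber spaces, as in \cite{Bi5,KX}.

\begin{proposition}\label{fixed}
For every $d$ there is $v$ with the following property. Let $(P,B)$ be a dlt Calabi-Yau pair over $\kk$, with $P$ rationally connected of dimension at most $d$. Let $X$ be a non-uniruled stratum and $\kk'=H^0(X,\cO_X)$. Then $[\kk':\kk]\leq v$, and $X$ has a $v$-polarized model over $\kk'$.
\end{proposition}

\begin{proof}
We use induction on $d$, and may assume that $\dim P>0$. By (B), we are free to change the crepant model and the minimal stratum.

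Let $W_0$ be a $\QQ$-factorial terminalization of $P$. Running the canonical MMP repeatedly gives birational contractions $W_i\dto W_i'$ and Mori fiber spaces $W_i'\to W_{i+1}$. The sequence ends with a Fano variety $W=W_m'$ of positive dimension. By \cite[Corollary 1.2]{Bi5}, the $\QQ$-Gorenstein base of an $\epsilon$-lc Fano fibration of bounded dimension is $\epsilon'$-lc with $\epsilon'$ bounded below. So $W$ is bounded by \cite[Theorem 1.1]{Bi3}, and a bounded multiple $H$ of $-K_W$ is very ample of bounded degree. By (D), all $W_i$ and $W_i'$ carry Calabi-Yau pairs with compatible lc places. By (C), applied at each step, we may assume that $P\to W$ is a morphism.

\smallskip
Let $Z$ be a minimal lc center of $(W,B_W)$, or $Z=W$ if this pair is klt. We claim that $Z$ has bounded degree. If $Z\neq W$, the proof of Lemma \ref{place}(b) exhibits $Z$ as a component of the non-klt locus of a pair $(W,\Delta)$ with $K_W+\Delta$ numerically small. By Nadel vanishing and Castelnuovo-Mumford regularity, the multiplier ideal of $\Delta$ twisted by $(d+1)H$ is globally generated. B\'ezout's theorem gives the claim.

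\smallskip
Next we find a stratum $S$, on a suitable model, that is rationally connected over $Z$. If $Z=W$, take $S=P$. Otherwise Lemma \ref{place}(b), applied to the identity of $W$, gives an lc place of $W$ that is rationally connected over $Z$. It remains to find, for any lc place $T$ of $W_{i+1}$, an lc place of $W_i'$ that is rationally connected over $T$.

Work near the generic point of $T$ on a model of $W_{i+1}$, and take a log resolution of $W_i'$ that maps to this model. Raise to $1$ the coefficients of the exceptional divisors and of the components of the fiber $F_T$ over $T$. One of the latter is an lc place, so (C) applies. We get a crepant dlt model $(V,B_V)$ on which all components of $F_T$ lie in $\lfloor B_V\rfloor$. Its generic fiber is obtained from a klt Fano variety by extracting lc places, so it has a big klt Calabi-Yau boundary. Extend this boundary to a divisor $\Delta_1$, not necessarily effective, with $K_V+\Delta_1$ relatively trivial. For $0<t\ll s\ll 1$, the boundary $(1-t)B_V+t\Delta_1-sF_T$ is effective, klt and relatively big. Thus $V$ is relatively of Fano type, and Lemma \ref{place}(b) gives the required place. We extract the last place $S$ on a dlt modification of $P$.

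\smallskip
We may take $X\subseteq S$. Then $X$ dominates $Z$ by minimality of $Z$. The generic fiber of $S\to Z$ is a rationally connected dlt Calabi-Yau pair of dimension less than $d$. Let $X\to Z'\to Z$ be the Stein factorization. By induction, $Z'\to Z$ has bounded degree and the generic fiber of $X\to Z'$ has a model with a bounded polarization. Hence $[\kk':\kk]$ and the degree of $H$ on $Z'$ are bounded, and Proposition \ref{glue} applies.
\end{proof}

\smallskip
In the last result of this section the order of the group is not bounded. The passage to a cyclic subgroup follows an idea of \cite{KL}.

\begin{proposition}\label{group}
For every $n$ there is $v$ with the following property. If $R$ is a complex weak Calabi-Yau variety of dimension at most $n$, and $\Gamma\subset\Aut(R)$ is a finite group with $R/\Gamma$ rationally connected, then $R$ is $v$-polarized.
\end{proposition}

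\begin{proof}
We start with two special cases. The quotient with its branch divisor is a klt Calabi-Yau pair with standard coefficients. It is $\epsilon(n)$-lc by \cite[Theorem 1.5]{HMX}. By \cite[Theorem 1.6]{Bi5}, it is isomorphic in codimension one to a bounded variety, on which the branch divisor has bounded degree. If $|\Gamma|$ is bounded, we normalize this variety in $\CC(R)$. We conclude that $R$ is isomorphic in codimension one to a bounded variety and has a $\Gamma$-invariant big divisor of bounded volume.

If $\Gamma$ is cyclic, it is a quotient of the first orbifold homology group of the smooth locus of this bounded variety. These groups are finite, since the variety is klt and rationally connected. Only finitely many occur in a bounded family. So $|\Gamma|$ is bounded, and the same conclusions hold.

\smallskip
In general, $R$ has a quasi-\'etale cover $A\times Y$ with $A$ abelian and $Y=\prod_iY_i$, where $\dim Y_i\geq 2$ and the tangent sheaf of every quasi-\'etale cover of $Y_i$ is stable \cite{GGK,HP}. We may assume that $A\times Y$ is Galois over $R/\Gamma$. Indeed, the Galois closure $\hat R$ is quasi-\'etale over $A\times Y$. Its Galois group preserves the trivial summand of the tangent sheaf and permutes the others, because there are no nonzero maps between different summands. The fundamental groups of the general leaves thus generate an invariant subgroup of finite index in $\pi_1(\hat R_{\rm reg})$, and this subgroup defines a product cover. The Galois group $G$ of $A\times Y$ over $R/\Gamma$ acts diagonally on $A$ and $Y$ and permutes the $Y_i$.

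\smallskip
Let $G_i\subset\Aut(Y_i)$ be the image of the stabilizer of the $i$-th factor. Then $R/\Gamma$ dominates a symmetric power of $Y_i/G_i$. If $Y_i/G_i$ were non-uniruled, it would have Kodaira dimension zero by Remark \ref{nonuni}, and so would its symmetric powers by \cite{AA}. Hence it is uniruled, and the quotient pair has a divisorial valuation of log discrepancy less than $1$. Let $I\subset G_i$ be the cyclic inertia group of an extension of it to $Y_i$. The induced valuation on $Y_i/I$ has the same log discrepancy, so $Y_i/I$ is uniruled. It is even rationally connected, since a nontrivial rational quotient would destabilize the cotangent sheaf of $Y_i$. By the cyclic case, $Y$ is isomorphic in codimension one to a bounded variety $Y'$.

\smallskip
It follows that the image of $G$ in $\Aut(Y)$ has bounded order. Indeed, it acts on $H^2(Y'_{\rm reg},\ZZ)$ through a group of bounded order, by Minkowski's theorem. Since $h^1(\cO_{Y'})=0$, the kernel preserves a very ample linear system of bounded degree on $Y'$. The group of projective automorphisms of $Y'$ is finite, because $Y'$ is not uniruled, and its order is bounded in a bounded family. The first special case now gives a $G$-invariant big divisor $L_Y$ on $Y$ of bounded volume.

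The group $G_0$ of linear parts of the action on $A$ also has bounded order by Minkowski's theorem. If $\gamma_0$ denotes the linear part of $\gamma$, the map $x\mapsto\sum_{\gamma\in G}\gamma_0^{-1}(\gamma x)$ induces a surjection $A/G\to A/G_0$. So $A/G_0$ is rationally connected, and $A$ has a $G_0$-invariant big divisor $L_A$ of bounded volume.

\smallskip
Write $R=(A\times Y)/N$ with $N$ normal in $G$. We may assume from the start that no nontrivial element of $N$ acts on $A$ by a translation and on $Y$ trivially, by dividing $A$ by such elements. Then $|N|$ is bounded. The divisor $\sum_{\gamma\in N}\gamma^*(L_A+L_Y)$ is numerically equivalent to $|N|(L_A+L_Y)$. It descends to a big Weil divisor of bounded volume on $R$.
\end{proof}

\section{Complete intersections and Calabi-Yau pairs}\label{secci}
Theorem \ref{main} assumes nothing about the singularities of $\sum_iF_i$ away from $X$. We first show that they are automatically mild.

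\begin{proposition}\label{cipair}
In the setting of Theorem \ref{main}, $(P,\sum_iF_i)$ is a Calabi-Yau pair, and $X$ is birational to a non-uniruled stratum of a dlt modification.
\end{proposition}

\begin{proof}
The $F_i$ form a regular sequence along $X$, and $K_X\sim 0$. By inversion of adjunction \cite{Ka}, applied $k$ times, the pair is lc near $X$. It has simple normal crossings at the generic point of $X$. Take a $\QQ$-factorial dlt modification $(P',B')$ that is an isomorphism at this point. Thus $K_{P'}+B'\sim 0$ and $(P',B'_{\rm red})$ is dlt. Let $N$ be the union of the components of $B'$ with coefficient greater than $1$. It is disjoint from the transform of $X$.

We claim that a stratum $T$ of $(P',B'_{\rm red})$ which contains a stratum disjoint from $N$ is itself disjoint from $N$. We use induction on $\dim T$, and may assume that the containment is strict. By induction, some boundary component of $T$ avoids $N$. Any boundary component that meets it contains a stratum disjoint from $N$, so it avoids $N$ too. Hence a whole connected component of the non-klt locus of $(T,B'_T)$ avoids $N$. If $T$ met $N$, this pair would not be lc and would have disconnected non-klt locus. This is impossible when $K_T+B'_T\simq 0$, by \cite[Theorem 1.1]{FS}. For $T=P'$ the claim says that $N$ is empty.
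\end{proof}

\smallskip
For a variety $Y$ we denote by $\pi:Y\dto R(Y)$ the maximal rationally connected fibration, and call $R(Y)$ the rational quotient. It is non-uniruled. If $Y$ underlies a dlt pair, then $\pi$ is almost holomorphic \cite{HM}. Parts (a) and (b) below follow the proof of \cite[Proposition 19]{KX}.

\begin{lemma}\label{mrc}
Let $(Y,B)$ be a dlt Calabi-Yau pair. Let $R$ be a high smooth model of $R(Y)$, so that each prime divisor of $Y$ dominates $R$ or a divisor of $R$.
\begin{itemize}
\item[(a)] The moduli part $M_R$ is numerically trivial, and $\Delta_R$ has coefficient zero along every divisor dominated by a divisor of $Y$.
\item[(b)] Every stratum dominates $R$.
\item[(c)] If $S$ is a component of $\lfloor B\rfloor$ with $\dim R(S)=\dim R$, then the normalization $Y^\sharp$ of $Y$ in $\CC(Y)\otimes_{\CC(R)}\CC(R(S))$ is quasi-\'etale over $Y$.
\end{itemize}
\end{lemma}

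\begin{proof}
The divisors in (a) have nonnegative coefficients in $\Delta_R$, and the pullbacks of all other divisors of $R$ are exceptional over $Y$. Moreover, $K_R$ is pseudoeffective and $M_R$ is nef. Intersecting $K_R+\Delta_R+M_R\simq 0$ with the image of a general complete intersection curve of $Y$ gives (a). In particular, $B$ has no vertical components. Applying this to dlt modifications, we see that all lc places are horizontal. This gives (b), since $\pi$ is almost holomorphic.

For (c), let $w\subset R$ be a prime divisor dominated by a divisor of $Y$. By (C), over a neighborhood of its generic point there is a crepant dlt model $(Y_0,B_0)$ on which $\pi$ is a projective morphism and $S$ is a divisor. By (a), the pair $(Y_0,B_0+\pi^*w)$ is lc. By adjunction, $\pi^*w|_S$ is reduced. So the Stein factorization of $S\to R$, which is a model of $R(S)$, is unramified over $w$.
\end{proof}

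\section{Reduction of the codimension}\label{secred}
In this section we find a rationally connected stratum of bounded dimension. All dlt pairs $(Y,B)$ are assumed to have $\QQ$-Cartier components of $\lfloor B\rfloor$. This property passes to strata, because the restriction of a component is a disjoint union of components.

\begin{definition}
Let $(T,B)$ be a dlt Calabi-Yau pair with $r=\dim R(T)>0$. Let $L$ be a $\QQ$-Cartier divisor on $T$, and let $H$ be a semiample $\QQ$-divisor on a smooth model $R$ of $R(T)$. We write $H\preceq L$ if $L-\pi^*H$ is $\QQ$-effective on a resolution of $T$. Equivalently, for divisible $m$ there is $\varphi\neq 0$ with $\varphi\cdot H^0(R,mH)\subseteq H^0(T,mL)$. We use the same notation when $L$ is a divisor on a stratum of $T$. Put
$$\Phi_T(L)=\sup\,\{(H^r)^{1/r}: H\preceq L\}.$$
\end{definition}

The function $\Phi_T$ is finite on $\QQ$-effective classes and positive on big ones. It is homogeneous, and it does not decrease when an effective divisor is added. It is concave by the Khovanskii-Teissier inequality.

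\begin{lemma}\label{two}
Let $A$ be ample on $T$, and let $E\geq 0$ be supported on $\lfloor B\rfloor$, with $A-E$ big. If $\Phi_T(A-E)<\Phi_T(A)$, then two distinct lc places of $(T,B)$ are rationally connected over $R(T)$.
\end{lemma}

\begin{proof}
Choose $H\preceq A$ with $(H^r)^{1/r}>\Phi_T(A-E)$. Take a log resolution on which an effective representative of $A-\pi^*H$ has normal crossings with the boundary, and pass by (C) to a dlt modification $(T',B')$. There
$$A-E\simq H'+D+G^+-G^-.$$
Here $H'$ is the transform of a general representative of $H$, the divisor $D\geq 0$ contains no stratum, and $G^\pm\geq 0$ are supported on $\lfloor B'\rfloor$ and have no common component. If $D-G^-$ were pseudoeffective, we would have $H\preceq(1+\delta)(A-E)$ for all rational $\delta>0$, contrary to the choice of $H$.

So the MMP for the dlt pair $(T',B'+\epsilon(D-G^-))$ ends with a Mori fiber space $V\to Z$. The pair $(V,B_V)$ is crepant to $(T,B)$. The general fiber is rationally connected, so $\pi$ factors through $Z$. Let $C$ be a general curve in a general fiber. Then $H'\cdot C=0$, $(D-G^-)\cdot C<0$ and $(A-E)\cdot C>0$. Hence $G^-\cdot C>0$ and $G^+\cdot C>0$, and $\lfloor B_V\rfloor$ has two distinct horizontal components $B_1$ and $B_2$.

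Each $-(K_V+B_i)$ is therefore ample over $Z$. Lemma \ref{place}(a), applied over the generic point of $Z$, gives an lc place of $(V,B_i)$ that is rationally connected over $Z$, and so over $R(T)$. It is also an lc place of $(V,B_V)$. Its center lies in $B_i$ because $V$ is klt. It does not lie in the other component because $(V,B_1+B_2)$ is lc. So the two places are distinct.
\end{proof}

\smallskip
Our next goal is to extend the relation $H\preceq A$ from a boundary component to the whole variety. We begin with a base of dimension one.

\begin{lemma}\label{curve}
Let $f:T\to C$ be a contraction onto a smooth curve, and let $(T,B)$ be a pair with $K_{T/C}+B\equiv 0$ and dlt general fiber. Suppose that $B\geq\sum_iB_i$ with $B_i$ effective and $\QQ$-Cartier, and that the horizontal strata are the horizontal components of the intersections of the $B_i$. If an $f$-nef $\QQ$-divisor $L$ is pseudoeffective on every minimal horizontal stratum, then $L$ is nef.
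\end{lemma}

\begin{proof}
We use the following consequence of weak positivity \cite[Theorem 1.1]{Fu2}: if $\Delta\geq 0$ is lc on the general fiber and $K_{T/C}+\Delta$ is $f$-ample, then $K_{T/C}+\Delta$ is nef.

After adding a small ample divisor, we may assume that $L$ is $f$-ample. Let $F$ be a fiber, and let $\nu$ be the least real number such that $N=L+\nu F$ is nef. Suppose that $\nu>0$. Take for $\Delta$ the sum of $B-\epsilon B_i$ and a general representative of an ample class $L+\nu'F$, and let $\nu'$ decrease to $\nu$. We see that $N-\epsilon B_i$ is nef for small $\epsilon>0$.

Call a subvariety $V$ null if $N^{\dim V}\cdot V=0$. A minimal horizontal stratum $X$ is not null, since $N|_X$ is big. Suppose that some null subvariety contains $X$, and let $V$ be a minimal one. Some $B_i$ contains $X$ but not $V$, and
$$0\leq(N-\epsilon B_i)\cdot N^{\dim V-1}\cdot V=-\epsilon\,B_i\cdot N^{\dim V-1}\cdot V.$$
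So all components of $V\cap B_i$ are null, which contradicts minimality.

The augmented base locus of $N$ is the union of the null subvarieties \cite{Bi2}, so it contains no horizontal stratum. Hence, for some rational $\nu'<\nu$, the class $L+\nu'F$ has an effective representative $D$ that contains no horizontal stratum. Taking $\Delta=B+\epsilon D$ shows that $L+\nu'F$ is nef, a contradiction.
\end{proof}

\begin{lemma}\label{minimal}
Let $(Y,B)$ be a $\QQ$-factorial dlt Calabi-Yau pair. Let $D$ be semiample on $Y$, and let $H$ be semiample on a smooth model $R$ of $R(Y)$. If $H\preceq D|_X$ for every minimal stratum $X$, then $D-\pi^*H$ is pseudoeffective on a resolution of $Y$.
\end{lemma}

\begin{proof}
Take $R$ as in Lemma \ref{mrc}. We apply semistable reduction \cite{AK}, in the form of \cite{ALT}. It gives an alteration $R'\to R$ and a model $f:Y'\to R'$ of the base change, with $Y'$ and $R'$ smooth and $f$ toroidal, equidimensional and with reduced fibers. We may assume that $Y'\to Y$ is a morphism and that the crepant pullback $\Delta'$ of $B$ is toroidal. Let $B'$ be the positive part of the horizontal part of $\Delta'$. By (D),
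$$K_{Y'/R'}+B'\simq E+f^*M_{R'},\qquad E=B'-\Delta'+f^*\Delta_{R'},$$
and $M_{R'}\equiv 0$ by Lemma \ref{mrc}.

The coefficient of a divisor $w'$ in $\Delta_{R'}$ is the largest coefficient in $\Delta'$ of a component of $f^*w'$. So $E$ is effective and satisfies the assumptions of (C). It is also exceptional over $Y$. Indeed, by Lemma \ref{mrc}(a), a vertical divisor of $Y$ has multiplicity one in its fiber and does not occur in $B$. A divisor above it with ramification index $e$ therefore has coefficient $1-e$ in both $\Delta'$ and $f^*\Delta_{R'}$.

\smallskip
Let $D'$ be the pullback of $D$ plus a small ample divisor. Contract $E$ by (C), and then run the MMP over $R'$ for the transform of $D'$. Since $D'$ is ample, the second program consists of flops, and after a perturbation it is an MMP for a klt pair with big boundary. We obtain $(\cY,B_\cY)\to R'$ with $K_{\cY/R'}+B_\cY\equiv 0$ and with $D_\cY$ relatively nef. Both programs are isomorphisms at the generic points of the strata. They preserve log canonicity of the boundary plus the pullback of any normal crossing divisor of $R'$. So the family is locally stable \cite[Corollary 4.55]{Ko2}, and $K_{\cY/R'}+B_\cY$ commutes with base change.

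By (B), the minimal strata of $Y'$ dominate minimal strata of $Y$. On a common resolution, $D_\cY-D'$ is effective and contains no stratum. Hence $D_\cY-H$ is $\QQ$-effective on each minimal stratum of $\cY$, where $H$ also denotes its pullback.

\smallskip
Let $C$ be a curve through a very general point of $\cY$. If it is vertical, then $(D_\cY-H)\cdot C\geq 0$. Otherwise, pull the family back to the normalization of $C$. Lemma \ref{curve} gives the same inequality. So $D_\cY-H$ is pseudoeffective by \cite{BDPP}. Only divisors exceptional over $Y$ were contracted. Pushing forward to $Y$ and letting the ample perturbation tend to zero, we find that $D$ minus the transform of $H$ is pseudoeffective on $Y$. As $\pi^*H$ is nef, the statement follows from the negativity lemma.
\end{proof}

\begin{proposition}\label{ext}
Let $(Y,B)$ be a dlt Calabi-Yau pair, and let $S$ be a component of $\lfloor B\rfloor$ that is rationally connected over $R(Y)$. Then $\Phi_S(A|_S)\leq\Phi_Y(A)$ for every ample $\QQ$-divisor $A$ on $Y$.
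\end{proposition}

\begin{proof}
The idea is to remove from $A$ as much of the boundary as possible, and then to apply Lemma \ref{minimal}. Let $H\preceq A|_S$. Choose $m$ such that $mH$ is base point free, all sections of $mA|_S$ extend to $Y$, and $\varphi\Lambda\subseteq H^0(S,mA)$ for $\Lambda=H^0(R,mH)$. Consider the subspaces of $H^0(Y,mA)$ defined by lower bounds on the orders of vanishing along finitely many lc places. Among those whose restriction to $S$ contains $\varphi\Lambda$, choose one of the least dimension and call it $V$.

\smallskip
Take a log resolution which resolves $V$ and on which these places appear, and pass by (C) to a dlt modification $\mu:(Y',B')\to(Y,B)$. Let $D_0$ be the part of the fixed divisor of $V$ that is supported on $\lfloor B'\rfloor$, and put $D=m\mu^*A-D_0$. Then $H^0(Y',D)=V$, and a general member of $|D|$ contains no stratum. For $0<\delta\ll\epsilon\ll 1$ we have
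$$\epsilon D\simq K_{Y'}+(B'-\epsilon D_0-\delta\mu^*\lfloor B\rfloor)+\mu^*(\epsilon mA+\delta\lfloor B\rfloor).$$
The first bracket is a klt boundary and the second is ample. So the $D$-MMP ends with a model $Y_1$ on which $D$ is semiample. It is also an MMP for the dlt pair $(Y',B'+\epsilon D)$, and it is an isomorphism outside the base locus of $|D|$. Thus $Y_1$ is a crepant dlt model whose strata correspond birationally to those of $Y'$. Let $h:Y_1\to Z$ be the contraction defined by $D$.

We claim that $mH\preceq D|_X$ for every minimal stratum $X$ of $Y_1$. This is clear if $X=S$. Otherwise, let $E_X$ be an lc place with center $X$. The sections in $V$ that vanish on $X$ form a proper subspace $V_X$, defined by one more condition along $E_X$. By minimality,
\begin{equation}\label{notall}
\varphi\Lambda\not\subseteq V_X|_S.
\end{equation}

\smallskip
We first show that $h(X)$ meets $h(S)$. Take $D$ general in its linear system, and let $\rho:Y_2\to Y_1$ be a log resolution on which $E_X$ appears. Write the crepant boundary as $\Sigma+\Delta$, with $\Sigma$ reduced and all coefficients of $\Delta$ less than $1$. For $M=\lceil\rho^*D-\Delta\rceil$ we have $H^0(Y_2,M)=V$ and
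$$M-S-E_X\simq K_{Y_2}+(\Sigma-S-E_X)+(M-\rho^*D+\Delta)+\rho^*D.$$
The two brackets form a normal crossing boundary, and $\rho^*D$ is the pullback of an ample $\QQ$-divisor on $Z$. The Ambro-Fujino vanishing theorem \cite[Theorem 6.3]{Fu1} gives $H^1(Z,(h\rho)_*\cO(M-S-E_X))=0$. So $V$ surjects onto the sections of
$$(h\rho)_*\cO(M)\,/\,(h\rho)_*\cO(M-S-E_X).$$
This sheaf is supported on $h(S)\cup h(X)$. If the union were disjoint, every section in $V$ would agree on $S$ with a section in $V_X$, contrary to \eqref{notall}.

\smallskip
By (B), $X$ is therefore $\PP^1$-linked over $Z$ to a minimal stratum $X'\subseteq S$. The birational map $X'\dto X$ commutes with $h$. It also commutes with $\pi$, because all strata dominate the non-uniruled variety $R$. Choose lifts $\psi_\lambda\in V$ of $\varphi\lambda$ that depend linearly on $\lambda\in\Lambda$. By \eqref{notall}, some $\psi_{\lambda_0}$ does not vanish on $X$. The functions $\psi_\lambda/\psi_{\lambda_0}$ come from $Z$ and are regular at the generic point of $h(X)=h(X')$. They are equal to $\lambda/\lambda_0$ on $S$, hence on $X'$, hence on $X$. This proves the claim.

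By Lemma \ref{minimal}, $D-m\pi^*H$ is pseudoeffective. On a common resolution, $mA$ exceeds the pullback of $D$ from $Y_1$ by an effective divisor. So $H\preceq(1+\delta)A$ for every rational $\delta>0$.
\end{proof}

\smallskip
We can now prove the main result of this section.

\begin{theorem}\label{red}
Let $(P,B)$ be a dlt Calabi-Yau pair whose minimal strata have dimension $n$, and let $B_i$ be the components of $\lfloor B\rfloor$, assumed $\QQ$-Cartier. Suppose that
\begin{equation}\label{positive}
\sum_ia_iB_i\simq A+G,
\end{equation}
where $a_i\geq 0$, $A$ is ample, and $G\geq 0$ contains no stratum. Then $(P,B)$ has a rationally connected stratum of dimension at most $2n$.
\end{theorem}

\begin{proof}
Let $d_r$ be the least dimension of a stratum $S$ with $\dim R(S)\leq r$. Since $d_n\leq n$, it suffices to show that $d_{r-1}\leq d_r+1$ for $r\geq 1$. Suppose that this fails for some $r$, and put $d=d_r$. Then
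\begin{equation}\label{gap}
\dim R(T)>r\ \text{ if }\dim T<d,\qquad \dim R(T)\geq r\ \text{ if }\dim T\leq d+1
\end{equation}
for all strata $T$. Let $e(T)$ be the number of components of a general fiber of $X\dto R(T)$, where $X$ is a minimal stratum in $T$. By (B), it does not depend on $X$. Among the strata with $\dim S=d$ and $\dim R(S)=r$, choose one that minimizes
$$\Psi(S)=e(S)^{1/r}\,\Phi_S(A).$$
Here and below we omit restrictions and pullbacks from the notation.

\smallskip
Put $a=\sum_ia_i$. For small $\epsilon>0$, concavity and \eqref{positive} give
$$\sum_i\frac{a_i}a\,\Phi_S(A-\epsilon B_i)\leq\Phi_S\Big(A-\frac\epsilon a\sum_ia_iB_i\Big)\leq\Big(1-\frac\epsilon a\Big)\Phi_S(A).$$
So there is an $i$ with $\Phi_S(A-\epsilon B_i)<\Phi_S(A)$ for arbitrarily small $\epsilon$. This $B_i$ contains $S$. Otherwise Lemma \ref{two} would give an lc place of $(S,B_S)$ that is rationally connected over $R(S)$, and its center would contradict \eqref{gap}.

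Let $Y$ be the stratum of dimension $d+1$ such that $S$ is a component of $Y\cap B_i$. By Lemma \ref{mrc}(b) and \eqref{gap}, $\dim R(Y)=r$. Let $Y^\sharp\to Y$ be the quasi-\'etale cover of Lemma \ref{mrc}(c). It is \'etale over the smooth locus, so it carries a dlt Calabi-Yau pair, again with $\QQ$-Cartier components of the reduced boundary. Its rational quotient is $R(S)$, and $S$ lifts to a boundary component with $S|_S=B_i|_S$. The strata of $Y^\sharp$ are finite over strata of $Y$, so they also satisfy \eqref{gap}. We take $\epsilon$ so small that $A-\epsilon S$ is ample on $Y^\sharp$.

\smallskip
The nonzero elements of a space $\varphi\cdot H^0(R(S),mH)$ on $Y^\sharp$ all vanish to the same order along $S$. Removing this multiple of $S$ and restricting gives the first inequality in
$$\Phi_{Y^\sharp}(A-\epsilon S)\leq\sup_{u\geq\epsilon}\Phi_S(A-uB_i)\leq\Phi_S(A-\epsilon B_i)<\Phi_S(A)\leq\Phi_{Y^\sharp}(A).$$
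The second follows from the third by concavity, and the last is Proposition \ref{ext}. By Lemma \ref{two}, two lc places of $Y^\sharp$ are rationally connected over $R(S)$. By \eqref{gap}, their centers are divisors. So $Y^\sharp$ has a boundary component $S'\neq S$ that is rationally connected over $R(S)$. Lemma \ref{two} on $S'$, together with \eqref{gap}, shows that subtracting $\epsilon S$ does not change $\Phi_{S'}(A)$. Using Proposition \ref{ext} once more, we get
$$\Phi_{S'}(A)=\Phi_{S'}(A-\epsilon S)\leq\Phi_{Y^\sharp}(A-\epsilon S)<\Phi_S(A).$$

\smallskip
The image $S''\subset Y$ of $S'$ is a stratum of dimension $d$ with $\dim R(S'')=r$. Let $q$ be the degree of the map $R(S)=R(S')\dto R(S'')$. Pulling back divisors from $R(S'')$ gives $q^{1/r}\Phi_{S''}(A)\leq\Phi_{S'}(A)$. Moreover,
$$e(S)\deg(R(S)/R(Y))=e(Y)=e(S'')\deg(R(S'')/R(Y)),$$
so $e(S'')=q\,e(S)$. Therefore $\Psi(S'')\leq e(S)^{1/r}\Phi_{S'}(A)<\Psi(S)$, which contradicts the choice of $S$.
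\end{proof}

\section{The main result}\label{secmain}
In this section we remove the assumption \eqref{positive} and put the pieces together.

\begin{theorem}\label{pairs}
For every $n$ there is $v$ with the following property. Let $(P,B)$ be a dlt Calabi-Yau pair with $P$ rationally connected, and let $X$ be a non-uniruled stratum of dimension $n$. Then $X$ has a $v$-polarized model. In particular, the set of such $X$ is birationally bounded.
\end{theorem}

\begin{proof}
By \cite[Theorem 49]{KX}, there are a crepant birational Calabi-Yau pair $(\bar P,\bar B)$ and a contraction $\bar P\to Z$ with the following properties. Every lc center dominates $Z$. Some effective relatively ample divisor $\bar A$ has support $\lfloor\bar B\rfloor$. The map $\bar P\dto P$ is an isomorphism outside $\lfloor\bar B\rfloor$, so every lc center lies in $\lfloor\bar B\rfloor$.

On a log resolution of $\bar P$, the pullback of $\bar A$ minus a small exceptional divisor is ample over $Z$. It has positive coefficients along all lc places on this resolution. Push it to the dlt modification given by (C), which we take as the new $(P,B)$; by (B) this does not change $X$ birationally. The map from the resolution is an isomorphism at the generic points of the strata, so \eqref{positive} holds over $Z$. By Theorem \ref{red}, the general fiber of $P\to Z$ has a rationally connected stratum of dimension at most $2(n-\dim Z)$.

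\smallskip
Let $X\to Z'\to Z$ be the Stein factorization, and let $\Gamma$ be the Galois group of $Z'$ over $Z$. Take a log resolution $\tilde P$ of the main component of $P\times_ZZ'$ that is an isomorphism over the generic points of the strata. Let $\Delta$ be the crepant pullback of $B$. The stratum $X$ lifts to a stratum $\tilde X$ that maps birationally onto $X$. Every prime divisor $w\subset Z'$ is dominated by a divisor of $X$, along which the crepant boundary of $\tilde X$ has coefficient zero. A component of the preimage of $w$ in $\tilde P$ that contains this divisor has coefficient zero in $\Delta$. So (C) contracts the negative part of $\Delta$ over $Z'$, and gives a dlt Calabi-Yau pair $P^\sharp\to Z'$.

By (B), the minimal strata of $P^\sharp$ are birational to $X$ over $Z'$. Hence all strata have connected general fibers over $Z'$. We conclude that $P^\sharp$ has a stratum $S$ of dimension at most $2n$ that is rationally connected over $Z'$, and we may assume that $X\subseteq S$.

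\smallskip
Put $R=R(S)=R(Z')$. The map $X\dto R$ is almost holomorphic with connected fibers. Proposition \ref{fixed}, applied to the generic fiber of $S\dto R$, shows that the generic fiber of $X\dto R$ has a model with a bounded polarization over $\CC(R)$. If $R$ is a point, we are done. In any case, $\Gamma$ acts on $\CC(R)$, and the quotient is rationally connected because it is dominated by $Z$.

\smallskip
We now choose a good model of $R$. Replace $X$ by a $\QQ$-factorial terminalization. Let $\Lambda\subset\CC(R)$ be a finite-dimensional $\Gamma$-invariant subspace that contains $1$ and generates the field. Let $D$ be the least divisor on $X$ with $\Lambda\subseteq H^0(X,D)$. The ring $\bigoplus_jH^0(X,jD)$ is finitely generated by \cite{BCHM}, and its graded pieces lie in $\CC(R)$. It is $\Gamma$-invariant, because by (B) the elements of $\Gamma$ lift to birational automorphisms of $X$, and these are isomorphisms in codimension one. We take its ${\rm Proj}$ as $R$. Then $\Gamma$ acts biregularly on $R$. The coordinate rings of the standard affine charts of $R$ are cut out in $\CC(R)$ by the valuations of prime divisors of $X$. So each prime divisor of $R$ is dominated by a divisor of $X$.

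By (C), we may assume that $X\to R$ is a morphism. By (D) and Remark \ref{nonuni}, $R$ is weak Calabi-Yau. Proposition \ref{group} gives a big Weil divisor of bounded volume on $R$. By (A), its ample model $R_1$ has a very ample divisor of bounded degree. Since $R\dto R_1$ is a birational contraction, (C) lets us assume that $X\to R_1$ is a morphism. Proposition \ref{glue} gives the polarized model of $X$, and (A) gives birational boundedness.
\end{proof}

\begin{theorem}\label{main}
Fix $n$. Let $P$ be a normal Gorenstein rationally connected projective variety of dimension $n+k$, and let $F_1,\ldots,F_k$ be effective Cartier divisors with $\sum_i F_i\sim -K_P$. Let $X$ be an $n$-dimensional connected component of the scheme $\bigcap_i F_i$ which has canonical singularities. Then the set of all such $X$, for all $k$, is birationally bounded.
\end{theorem}

\begin{proof}
Combine Proposition \ref{cipair} and Theorem \ref{pairs}.
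\end{proof}

\begin{remark}
The ambient varieties of \cite{BL} are canonical with nef and big anticanonical class. They are rationally connected by \cite{HM,Zh}, so Theorem \ref{main} contains the main theorem of \cite{BL}.
\end{remark}

\begin{corollary}\label{hodge}
In each dimension, the varieties of Theorem \ref{main} have only finitely many stringy $E$-functions. In particular, the smooth ones have bounded Hodge numbers.
\end{corollary}

\begin{proof}
By Theorem \ref{pairs} and (A), each $X$ is crepant birational to a variety with canonical singularities, trivial canonical class and a very ample divisor of bounded degree. The two have the same stringy $E$-function, and \cite[Corollary 3.3]{BL} applies.
\end{proof}

\section{Comments and questions}\label{seccomm}
One would like to replace birational boundedness in Theorem \ref{main} by boundedness. This fails already for surfaces in rational Gorenstein canonical threefolds. We start from an example of Oguiso and Sano \cite[Section 3]{Sa}, in which the ambient threefold is not $\QQ$-Gorenstein, and add a flip.

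\begin{example}\label{unbounded}
For $l>4$, let $S\subset\PP^3$ be a smooth quartic with $\Pic(S)=\ZZ H\oplus\ZZ C$, where $C$ is a smooth rational curve of degree $2l$. Let $S\to T$ contract $C$. Every ample Cartier divisor on $T$ has degree at least $4+2l^2$, so the surfaces $T$ are unbounded. Let $Y$ be the blowup of $\PP^3$ along the smooth rational curve in $|lH-C|$. Sano constructs a contraction $Y\to\bar Y$ of the curve $C$ that induces $S\to T$. On $Y$ the number $S\cdot C=8l-2l^2-2$ is negative and even.

Let $P\to\bar Y$ be the small modification on which the transform $S^+$ of $S$ is relatively ample. It is the flip of a plt pair $(Y,S+\epsilon D)$, where $D$ is equivalent to $S$ over $\bar Y$. The pair $(P,S^+)$ is plt with $K_P+S^+\sim 0$. So $P$ is canonical, it is smooth at the codimension one points of $S^+$, and $S^+$ is either $S$ or $T$. In both cases the Weil divisor class $S^+|_{S^+}$ is Cartier, because $S\cdot C$ is even. A local index one cover of the divisor $S^+$ therefore splits over $S^+$. But the preimage of $S^+$ in this cover is normal and connected, so the cover is trivial. Thus $S^+$ is Cartier and $P$ is Gorenstein.

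If $S^+=S$, then $P$ is smooth along $C$ and $K_P\cdot C<0$. Then $C$ would move, which is impossible. So $T$ is an anticanonical Cartier divisor in $P$.
\end{example}

\medskip
Rational connectedness cannot be weakened to uniruledness, or even to rational chain connectedness. Indeed, every projective $K3$ surface is a connected component of an anticanonical divisor in its product with $\PP^1$. It is also an anticanonical divisor in a Gorenstein projective cone over itself. By contrast, Theorem \ref{main} shows that a $K3$ surface or an abelian variety of given dimension at least two, with Picard rank one and large enough degree, is never such a complete intersection in a rationally connected variety.

\medskip
The number $2n$ in Theorem \ref{red} is optimal. For the product of $n$ copies of $\PP^2$ with a smooth cubic, the only rationally connected stratum is the whole variety. We have not tried to make the other constants explicit.

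\medskip
The threefolds of Example \ref{unbounded} are not Fano. We do not know whether the varieties of Theorem \ref{main} are bounded when $P$ is Fano, or of Fano type, and the divisors $F_i$ are arbitrary. Our proof changes the model of $X$ many times, and it gives no control over the original one.

\end{document}
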